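\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}

\numberwithin{equation}{section}

\newcommand{\td}{\mathrm{d}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}_+}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\beta_{\mathrm{eff}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ass}[thm]{Assumption}

\begin{document}
\title{Aging and Effective Temperature for Spherical Spin Glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper determines the long time behavior of the zero temperature dynamics of the spherical pure $p$-spin model, for every $p\ge3$. The energy approaches its threshold at the exact rate $t^{-2/3}$, and every finite time is forgotten. The aging regime has the effective temperature and the scaling form predicted by Cugliandolo and Kurchan, and in it a single spin is an Ornstein--Uhlenbeck process. To prove this, we rewrite the dynamical equations as a gradient flow on a Hilbert space of trees and show that its near maximizers are rigid.
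\end{abstract}
\maketitle

\section{Introduction}

A spin glass is a magnet whose couplings are random and compete with one another. The mean field models of such magnets, beginning with that of Sherrington and Kirkpatrick \cite{SK}, are well understood in equilibrium. The free energy is given by the Parisi formula \cite{Tal}, and generic models are ultrametric \cite{Pan}. The law of the individual spins has been described through stochastic processes, on the hypercube in \cite{AJ} and on the sphere in \cite{Adh}.

A glass in the laboratory does not reach equilibrium. It ages: the longer one waits, the more slowly it moves. In 1993, Cugliandolo and Kurchan \cite{CK} proposed an asymptotic solution for the dynamics of the spherical $p$-spin model started from a random point. Their solution, which became the basis of the mean field theory of glassy dynamics, makes four predictions.
\begin{enumerate}
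\item The energy tends to a threshold value, short of its equilibrium value.
\item The configuration at any fixed time is eventually forgotten. This is called weak ergodicity breaking.
\item On long time scales, response and correlation obey the fluctuation--dissipation relation at a single effective temperature, different from that of the bath \cite{CKP}.
\item On the same scales, the correlation of two times $s<t$ is proportional to $h(s)/h(t)$ for some function $h$.
\end{enumerate}

The equations behind these predictions \cite{CHS,CK} were derived rigorously in \cite{BDG2,DGM}. They have been analyzed at high temperature \cite{DGM} and from Gibbs distributed initial conditions \cite{DS}, and aging was proved for $p=2$ in \cite{BDG1}. For $p\ge3$ and a random start, Sellke \cite{Sel} proved the first prediction in the zero temperature limit, without a rate. We know of no published proof of the other three for any $p\ge3$. They cannot be taken for granted, since numerical work indicates that the Cugliandolo--Kurchan solution fails for mixed models \cite{FFR,FZ}. For pure models at zero temperature, the same work finds that the energy relaxes like $t^{-2/3}$.

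In this paper, we study the zero temperature dynamics on the sphere $S_N=\{\sigma\in\mathbb{R}^N:|\sigma|^2=N\}$. The Hamiltonian is the centered Gaussian process with
\begin{equation}
\operatorname{Cov}(H_N(\sigma),H_N(\sigma'))=N\xi(\langle\sigma,\sigma'\rangle/N),\qquad \xi(x)=x^p .
\end{equation}
In terms of i.i.d.\ standard Gaussian couplings,
\begin{equation}
H_N(\sigma)=\frac{1}{N^{(p-1)/2}}\sum_{i_1,\ldots,i_p}g_{i_1,\ldots,i_p}\sigma_{i_1}\cdots\sigma_{i_p}.
\end{equation}
The dynamics is the gradient flow
\begin{equation}\label{eq:flowN}
\dot\sigma=\nabla H_N(\sigma)-N^{-1}\langle\sigma,\nabla H_N(\sigma)\rangle\,\sigma .
\end{equation}

\begin{ass}\label{ass}
The integer $p$ is at least $3$, and $\sigma(0)$ is uniform on $S_N$ and independent of $H_N$.
\end{ass}

\subsection{Main Results}

We first recall the Cugliandolo--Kurchan equations at zero temperature. The unknowns are a symmetric correlation function $C(t,s)$, a response function $R(t,s)$ defined for $t\ge s$, and the energy $E(t)$. Write $\Sigma(t,s)=\xi''(C(t,s))R(t,s)$ and $\mu(t)=pE(t)$. For $t\ge s\ge0$,
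\begin{align}
\partial_tR(t,s)&=-\mu(t)R(t,s)+\int_s^t\Sigma(t,u)R(u,s)\,\td u,\label{eq:R}\\
\partial_tC(t,s)&=-\mu(t)C(t,s)+\int_0^t\Sigma(t,u)C(u,s)\,\td u+\int_0^s\xi'(C(t,u))R(s,u)\,\td u,\label{eq:C}\\
E(t)&=\int_0^t\xi'(C(t,u))R(t,u)\,\td u,\label{eq:E}
\end{align}
with $R(s,s)=C(s,s)=1$. This system has a unique continuous solution, and it satisfies $R\ge0$ and $0<C\le1$ (Lemma \ref{lm:flow}). The function $R(t,s)$ is the response at time $t$ to an impulse of magnetic field at time $s$.

For Langevin dynamics at a positive temperature, the overlaps and the energy per spin converge to the solution of the same system with the temperature added to $\mu$. This is proved in \cite{BDG2,DGM}; see \cite{Sel} for the passage from a soft to a hard spherical constraint. With probability tending to one, the vector field in \eqref{eq:flowN} has a Lipschitz constant independent of $N$. So on bounded time intervals, Gronwall's inequality lets the temperature tend to zero, both in the dynamics and in the equations. Hence, in probability as $N\to\infty$,
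\begin{equation}\label{eq:limit}
\langle\sigma(t),\sigma(s)\rangle/N\to C(t,s),\qquad H_N(\sigma(t))/N\to E(t).
\end{equation}
We use \eqref{eq:limit} only in Theorem \ref{thm:spin}. Define
\begin{equation}
E_\infty=2\sqrt{\frac{p-1}{p}},\qquad \chi_0=\frac{1}{\sqrt{p(p-1)}},\qquad \be=\frac{p-2}{\sqrt{p(p-1)}} .
\end{equation}
Throughout, $K$ denotes a positive constant that depends only on $p$ and may change from line to line.

\begin{thm}\label{thm:main}
Let $p\ge3$ and let $(C,R,E)$ solve \eqref{eq:R}--\eqref{eq:E}.
\begin{enumerate}
\item[(i)] \emph{Rate of relaxation.} For all $t\ge0$,
\[
K^{-1}(1+t)^{-2/3}\le E_\infty-E(t)\le K(1+t)^{-2/3}.
\]
\item[(ii)] \emph{Aging and weak ergodicity breaking.} For all $t\ge s\ge0$,
\[
1-K\frac{t-s}{(1+s)^{2/3}}\le C(t,s)\le K\Big(\frac{1+s}{1+t}\Big)^{1/(2p)}.
\]
\item[(iii)] \emph{Effective temperature.} For every continuous $\varphi:[0,1]\to\mathbb{R}$,
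\[
\lim_{t\to\infty}\int_0^t\varphi(C(t,s))R(t,s)\,\td s=\chi_0\,\varphi(1)+\be\int_0^1\varphi(c)\,\td c .
\]
\item[(iv)] \emph{Scaling form.} With $h_t(s)=C(t,s)$,
\[
\lim_{t\to\infty}\int_0^t\!\!\int_0^t\Big|C(s,s')-\frac{h_t(s)\wedge h_t(s')}{h_t(s)\vee h_t(s')}\Big|R(t,s)R(t,s')\,\td s\,\td s'=0 .
\]
\end{enumerate}
\end{thm}

Part (iii) is the relation $R=\be\,\partial_sC$ of the aging regime, written with the correlation as the variable of integration, in the spirit of \cite{FMPP}. If $s\mapsto C(t,s)$ is increasing, as is assumed in \cite{CK}, it says that
\[
\int_s^tR(t,u)\,\td u=\chi_0+\be\,(1-C(t,s))+o(1)
\]
whenever $C(t,s)$ stays away from $1$. This is the straight line of the fluctuation--dissipation plot. Its slope $\be$ equals, in absolute value, the slope at $E_\infty$ of the complexity of critical points computed in \cite{ABC}.

We can now describe the spins. Let $Z^1,Z^2,\ldots$ be independent stationary Ornstein--Uhlenbeck processes, that is, centered Gaussian processes with covariance $e^{-|\theta-\theta'|}$. Let $\theta_0=0$. Independently, let $\theta_1,\theta_2,\ldots$ be i.i.d., equal to $0$ with probability $1/(p-1)$ and standard exponential otherwise.

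\begin{thm}\label{thm:spin}
Suppose Assumption \ref{ass} holds, and fix $m$ and $n$. Let $s_0=t$, and choose $s_1,\ldots,s_n$ independently in $[0,t]$ with density proportional to $R(t,\cdot)$. As $N\to\infty$ and then $t\to\infty$, the array $(\sigma_i(s_l))_{1\le i\le m,\,0\le l\le n}$ converges in distribution to $(Z^i(\theta_l))_{1\le i\le m,\,0\le l\le n}$.
\end{thm}

Three things are not proved here. We do not treat positive temperature. We do not show that $C(t,\cdot)$ is monotone, which is why (iii) and (iv) are stated as averages against $R$. Finally, (ii) places the relaxation time after a wait $s$ between the orders $s^{2/3}$ and $s$, without identifying it.

We now outline the argument. We first show that $C(t,s)=\langle x_t,x_s\rangle$, where $x_t$ is the gradient flow of a polynomial $f$ on the unit sphere of a Hilbert space indexed by trees. Tree expansions of this kind are familiar for iterative algorithms \cite{BLM,JP}. Splitting a vector according to the depth of the trees gives the bound $E\le E_\infty$. That bound is known \cite{HS,Sel}, and our use of the Cauchy--Schwarz inequality, level by level, parallels the analysis of the incremental algorithms of \cite{Sub,AMS}. What we need is the remainder. It shows that a near maximizer of $f$ is approximately an explicit superposition of tensor powers of its own truncations, which we call its ancestors.

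The exponent $2/3$ comes from two estimates. A three-term recurrence, which must stay nonnegative but tends to oscillate, gives a lower bound on the gradient of $f$. A bound on the speed at which the flow reaches deep trees gives the converse.

Finally, $x_t$ is also a superposition of tensor powers of its past positions, with weights $R(t,\cdot)$. We show that the two superpositions coincide. The danger is that the response could hide in a large number of nearly orthogonal directions, as it would if there were a hierarchy of aging time scales. The rate of relaxation excludes this: the trajectory has length $O(t^{1/6})$, which is too short to visit enough directions.

\section{The Flow Equation on Trees}

From now on $k=p-1$.

\subsection{Construction of the auxiliary flow}

Let $\mathbb{T}$ be the set of finite rooted ordered trees in which every vertex has $0$ or $k$ children. The tree with one vertex is denoted by $o$ and has depth $0$. Every other tree is obtained in a unique way by joining $k$ trees to a new root, and is written $[\tau_1,\ldots,\tau_k]$. Let $\cH=\ell^2(\mathbb{T})$ and $e=\delta_o$. The formula
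\[
\Gamma(\delta_{\tau_1}\otimes\cdots\otimes\delta_{\tau_k})=\delta_{[\tau_1,\ldots,\tau_k]}
\]
defines an isometry from $\cH^{\otimes k}$ onto $e^\perp$. Let $P_j$ be the projection onto the trees of depth at most $j$, with $P_{-1}=0$. Then
\begin{equation}\label{eq:depth}
P_{j+1}\Gamma=\Gamma P_j^{\otimes k},\qquad j\ge-1 .
\end{equation}
Let $\cS$ be the set of unit vectors $y$ with nonnegative coordinates and $y(o)>0$. Define
\[
f(y)=\langle y,\Gamma y^{\otimes k}\rangle,\qquad S_yw=\frac1k\sum_{i=1}^k\Gamma\big(y^{\otimes(i-1)}\otimes w\otimes y^{\otimes(k-i)}\big).
\]
For a unit vector $y$, we have $S_y^*e=0$ and
\begin{equation}\label{eq:S}
\langle S_yw,S_yw'\rangle=\frac{\langle w,w'\rangle+(k-1)\langle w,y\rangle\langle w',y\rangle}{k},\qquad S_y^*\Gamma z^{\otimes k}=\langle y,z\rangle^{k-1}z .
\end{equation}
The gradient of $f$ on the unit sphere is
\begin{equation}\label{eq:v}
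v(y)=S_yy+kS_y^*y-pf(y)y .
\end{equation}

\begin{lm}\label{lm:flow}
The solution of $\dot x_t=\sqrt p\,v(x_t)$ with $x_0=e$ exists for all time and stays in $\cS$. The system \eqref{eq:R}--\eqref{eq:E} has a unique continuous solution. It satisfies $R\ge0$,
\[
C(t,s)=\langle x_t,x_s\rangle,\qquad E(t)=\sqrt p\,f(x_t),\qquad E'(t)=|\dot x_t|^2,
\]
and
\begin{equation}\label{eq:rep}
x_t=R(t,0)\,e+\sqrt p\int_0^tR(t,u)\,\Gamma x_u^{\otimes k}\,\td u .
\end{equation}
\end{lm}

The proof is a direct computation, given in Appendix \ref{appendix}.

\subsection{Comparison with the threshold energy}

Let
\[
\lambda(q)=\sqrt k\,q^{(k-1)/2},\qquad f_*=\int_0^1\lambda(q)\,\td q=\frac{2\sqrt k}{p},\qquad \eps(y)=f_*-f(y).
\]
Note that $\sqrt p\,f_*=E_\infty$ and $f_*<1$. For $y\in\cS$, put $c_j=|P_jy|$ and $\lambda_j=\lambda(c_j^2)$. The \emph{ancestors} of $y$ are the unit vectors $y_j=P_jy/c_j$ for $j\ge0$, together with $y_\infty=y$. With $c_\infty=1$,
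\begin{equation}\label{eq:anc}
\langle y_i,y_j\rangle=c_i/c_j,\qquad 0\le i\le j\le\infty .
\end{equation}
Let $T=\Gamma^*y$. For $j\ge0$, let $Q_j=P_j^{\otimes k}-P_{j-1}^{\otimes k}$. These are orthogonal projections with sum the identity. Define
\[
T_j=Q_jT,\qquad \hat T_j=\lambda_j^{-1}Q_jy^{\otimes k},\qquad \hat T=\sum_{j\ge0}\hat T_j .
\]
By \eqref{eq:depth} and the identity $\lambda(q)^2=kq^{k-1}$,
\begin{equation}\label{eq:norms}
|T_j|^2=c_{j+1}^2-c_j^2,\qquad |\hat T_j|^2=\lambda_j^{-2}\int_{c_{j-1}^2}^{c_j^2}\lambda(q)^2\,\td q\le c_j^2-c_{j-1}^2 .
\end{equation}
In particular, $|T|\le1$ and $|\hat T|\le1$. Summation by parts gives
\begin{equation}\label{eq:That}
\hat T=\sum_{0\le j\le\infty}w_j\,y_j^{\otimes k},\qquad w_\infty=\frac1{\sqrt k},\qquad w_j=\frac{k-1}{\sqrt k}\int_{c_j}^{c_{j+1}}\Big(\frac{c_j}{c}\Big)^k\td c .
\end{equation}

\begin{lm}\label{lm:rem}
For $y\in\cS$, the number $\eps=\eps(y)$ lies in $(0,1)$, and
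\[
\sum_{j\ge0}\lambda_j|T_j-\hat T_j|^2\le2\eps,\qquad \sum_{j\ge0}\big(c_j^{p/2}-c_{j-1}^{p/2}\big)^2\le K\eps .
\]
\end{lm}
\begin{proof}
We have $f(y)=\langle T,y^{\otimes k}\rangle=\sum_j\lambda_j\langle T_j,\hat T_j\rangle$, and so
\[
2f(y)=\sum_j\lambda_j|T_j|^2+\sum_j\lambda_j|\hat T_j|^2-\sum_j\lambda_j|T_j-\hat T_j|^2 .
\]
Since $\lambda$ is increasing, \eqref{eq:norms} shows that the second sum is at most $f_*$. The first sum is a lower Riemann sum for $f_*$. With $\lambda_{-1}=0$, it follows that
\[
2\eps\ge\sum_{j\ge0}\lambda_j|T_j-\hat T_j|^2+\sum_{j\ge0}\int_{c_{j-1}^2}^{c_j^2}(\lambda(q)-\lambda_{j-1})\,\td q .
\]
For $0\le a<b$, consider the ratio of $\int_a^b(\lambda(q)-\lambda(a))\,\td q$ to $(b^{p/4}-a^{p/4})^2$. It depends only on $a/b$, it is positive and continuous on $[0,1)$, and it has a positive limit at $1$. It is therefore at least $1/K$. This proves both inequalities, and also that $\eps>0$. Finally, $f(y)\ge0$ gives $\eps<1$.
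\end{proof}

For a tensor $U\in\cH^{\otimes k}$, let $U[y]\in\cH\otimes\cH$ be its contraction with $y^{\otimes(k-2)}$ in the first $k-2$ factors. We regard $U[y]$ as an operator on $\cH$, so that its norm is the Hilbert--Schmidt norm.

\begin{lm}\label{lm:close}
For $y\in\cS$ with $\eps=\eps(y)$, and for all $j\ge0$,
\begin{gather}
c_j-c_{j-1}\le K\eps^{1/p},\qquad c_j\le K\big((j+1)\eps\big)^{1/p},\label{eq:mesh}\\
|T-\hat T|\le K\eps^{1/p},\qquad |T[y]-\hat T[y]|\le K\eps^{1/3}.\label{eq:close}
\end{gather}
As $\eps(y)\to0$, the measure $\sum_{0\le j\le\infty}w_j\delta_{c_j}$ converges weakly on $[0,1]$ to
\begin{equation}\label{eq:nu}
\nu=k^{-1/2}\big(\delta_1+(k-1)\,\td c\big).
\end{equation}
\end{lm}
\begin{proof}
Both bounds in \eqref{eq:mesh} follow from the second inequality of Lemma \ref{lm:rem}. The first uses $(b-a)^{p/2}\le b^{p/2}-a^{p/2}$, and the second uses the Cauchy--Schwarz inequality. The first bound and \eqref{eq:That} give the convergence to $\nu$.

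Let $\eps^{1/p}\le\delta<1$, and let $j$ be the first index with $c_j\ge\delta$. Then $c_j\le K\delta$. Write $T-\hat T=U+U'$, where $U$ collects the levels $i<j$. By \eqref{eq:norms} and Lemma \ref{lm:rem},
\[
|U|\le K\delta,\qquad |U'|\le K\eps^{1/2}\delta^{-(k-1)/2}.
\]
Taking $\delta=\eps^{1/p}$ gives the first bound in \eqref{eq:close}. Since $U$ lies in the range of $P_{j-1}^{\otimes k}$, we also have $|U[y]|\le c_{j-1}^{k-2}|U|\le K\delta^{k-1}$, while $|U'[y]|\le|U'|$. Taking $\delta^{k-1}=\eps^{1/3}$ gives the second bound. This choice is allowed because $3(k-1)\ge p$.
\end{proof}

\subsection{The rate of relaxation}

\begin{lm}\label{lm:loj}
For every $y\in\cS$, we have $|v(y)|^2\ge\eps(y)^{5/2}/K$.
\end{lm}
\begin{proof}
Write $f(y)=f_*\cos\theta$ with $0<\theta\le\pi/2$, so that $pf(y)=2\sqrt k\cos\theta$ and $\eps(y)\le\theta^2$. Put
\[
z_n=k^{n/2}S_y^ny,\qquad b_n=\langle z_n,y\rangle,\qquad B_n=b_0+\cdots+b_n .
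\]
The vectors $z_n$ have nonnegative coordinates. Thus $b_n\ge0$, and $B_n\ge b_0=1$. By \eqref{eq:S}, for $n,m\ge1$,
\begin{equation}\label{eq:gram}
\langle z_n,z_m\rangle=\langle z_{n-1},z_{m-1}\rangle+(k-1)b_{n-1}b_{m-1}.
\end{equation}
In particular $\langle z_1,z_n\rangle=kb_{n-1}$, and \eqref{eq:v} gives
\begin{equation}\label{eq:rec}
b_{n+1}-2\cos\theta\,b_n+b_{n-1}=k^{-1/2}\langle v(y),z_n\rangle,\qquad n\ge1 .
\end{equation}
Let $W_n=z_0+\cdots+z_n$. Summing \eqref{eq:gram} gives
\[
|W_n|^2=|W_{n-1}|^2+2B_n-1+(k-1)B_{n-1}^2,
\]
and hence $|W_n|^2\le p(n+1)B_n^2$.

The solution of the homogeneous form of \eqref{eq:rec} with initial values $b_0,b_1$ is $\bar b_n=a\cos(n\theta-\phi)$, for some $a\ge1$ and some $\phi$. By variation of constants,
\[
b_n-\bar b_n=\frac1{\sqrt k}\Big\langle v(y),\sum_{i=1}^{n-1}\frac{\sin((n-i)\theta)}{\sin\theta}\,z_i\Big\rangle .
\]
As the $z_i$ have nonnegative coordinates, the sum has norm at most $|W_{n-1}|/\sin\theta$.

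Choose $n_0\le8/\theta$ with $\bar b_{n_0}\le-a/\sqrt2$. This is possible because the angles $n\theta$ advance in steps of at most $\pi/2$. Let $M=\max_{n\le n_0}b_n$. Since $B_{n-1}\le nM$ and $p/k\le4$, for $n\le n_0$ we obtain
\[
|b_n-\bar b_n|\le\eta M,\qquad \eta=\frac{2n_0^{3/2}|v(y)|}{\sin\theta}.
\]
Suppose that $\eta\le1/4$. Then $M\le a+M/4$, so $\eta M\le a/3$, and $b_{n_0}\le-a/\sqrt2+a/3<0$. This is impossible. Hence $\eta>1/4$, which gives $|v(y)|\ge\theta^{5/2}/K$.
\end{proof}

Write $\eps_t=\eps(x_t)$. Since $\dot\eps_t=-\sqrt p\,|v(x_t)|^2\le-\eps_t^{5/2}/K$, we conclude that
\begin{equation}\label{eq:upper}
\eps_t\le K(1+t)^{-2/3}.
\end{equation}
We next show that by time $t$ the flow reaches only trees of depth $O(t^{2/3})$.

\begin{lm}\label{lm:depth}
There is a constant $K_0=K_0(p)$ such that $|x_t-P_jx_t|\le e^{K_0-M}$ whenever $M\ge K_0$ and $j+1\ge M(1+t)^{2/3}$.
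\end{lm}
\begin{proof}
Let $r_j(t)=|x_t-P_jx_t|$, so that $r_{-1}=1$, and let $\Lambda=\sqrt{pk}$. We have
\[
|x_u^{\otimes k}-(P_{j-1}x_u)^{\otimes k}|^2=1-|P_{j-1}x_u|^{2k}\le k\,r_{j-1}(u)^2 .
\]
So by \eqref{eq:rep} and \eqref{eq:depth}, for $j\ge0$,
\begin{equation}\label{eq:tail}
r_j(t)\le\Lambda\int_0^tR(t,u)\,r_{j-1}(u)\,\td u .
\end{equation}
Put $I(t)=\int_0^t(2\Lambda-\mu(u))\,\td u$. Since $2\Lambda=pE_\infty$, \eqref{eq:upper} gives $0\le I(t)\le K(1+t)^{1/3}$.

Fix $\alpha\ge0$ and set $\gamma=2\Lambda(\cosh\alpha-1)$. By \eqref{eq:Rbound} and \eqref{eq:laplace} in the appendix,
\[
\Lambda\int_0^tR(t,u)\,e^{I(u)+\gamma u}\,\td u\le e^{I(t)+\gamma t-\alpha}.
\]
Induction on $j$ in \eqref{eq:tail} now gives $r_j(t)\le\exp(I(t)+\gamma t-(j+1)\alpha)$. Taking $\alpha=(1+t)^{-1/3}$, we obtain $r_j(t)\le\exp((K_0-M)(1+t)^{1/3})$ for a suitable $K_0\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (i) and (ii)]
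Recall that $E_\infty-E(t)=\sqrt p\,\eps_t$. The upper bound in (i) is \eqref{eq:upper}. For the lower bound, take $M=K_0+1$ in Lemma \ref{lm:depth}. Then $|P_jx_t|\ge1/2$ for some $j$ with $j+1\le K(1+t)^{2/3}$, and \eqref{eq:mesh} gives $(j+1)\eps_t\ge1/K$.

By the Cauchy--Schwarz inequality and (i),
\begin{equation}\label{eq:length}
\Big(\int_s^t|\dot x_u|\,\td u\Big)^2\le(t-s)(E(t)-E(s))\le K\frac{t-s}{(1+s)^{2/3}} .
\end{equation}
This gives the lower bound in (ii), because $1-C(t,s)=|x_t-x_s|^2/2$.

For the upper bound, let $r=(1+s)/(1+t)$, $M=K_0+\log(1/r)$ and $j+1=\lceil M(1+s)^{2/3}\rceil$. By \eqref{eq:mesh}, \eqref{eq:upper} and Lemma \ref{lm:depth},
\[
C(t,s)\le|P_jx_t|+|x_s-P_jx_s|\le K(Mr^{2/3})^{1/p}+r\le Kr^{1/(2p)} .\qedhere
\]
\end{proof}

\section{Reduction to the Ancestors}

In this section $y=x_t$, and $c_j,y_j,w_j,T,\hat T$ are the objects attached to $y$. The notation $o(1)$ refers to $t\to\infty$. Let $\rho_t(\td u)=\sqrt p\,R(t,u)\,\td u$ on $[0,t]$. By \eqref{eq:rep}, \eqref{eq:That} and \eqref{eq:close}, we have two superpositions
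\begin{equation}\label{eq:two}
T=\int x_u^{\otimes k}\,\rho_t(\td u),\qquad \hat T=\sum_{0\le j\le\infty}w_j\,y_j^{\otimes k},\qquad |T-\hat T|=o(1).
\end{equation}
We will show that $\rho_t$ is carried by the times $u$ at which $x_u$ is close to an ancestor of $y$.

\subsection{Common ancestors}

The overlap of two near maximizers comes entirely from a common ancestor.

\begin{lm}\label{lm:common}
There is a constant $K_1=K_1(p)$ with the following property. Let $z,z'\in\cS$ satisfy $\eps(z),\eps(z')\le\eps$, and let $\kappa=K_1\eps^{1/(2p)}$. If $\langle z,z'\rangle\ge\kappa$, then there is a level $j\ge0$ at which the ancestors satisfy
\[
\langle z_j,z'_j\rangle\ge1-\kappa,\qquad\text{and}\qquad\langle z-P_jz,z'\rangle\le\kappa .
\]
\end{lm}
\begin{proof}
Let $a_j=\langle P_jz,z'\rangle$. This sequence increases from $a_{-1}=0$ to $\langle z,z'\rangle$. Put $\varrho_j=\langle z_j,z'_j\rangle\in[0,1]$. Write $T(z)$, $\hat T(z)$ and $\lambda_j(z)$ for the objects attached to $z$. Then
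\[
\langle\hat T(z),\hat T(z')\rangle=\sum_{j\ge0}\frac{a_j^k-a_{j-1}^k}{\lambda_j(z)\lambda_j(z')}\le\sum_{j\ge0}\varrho_j^{k-1}(a_j-a_{j-1})\le\sum_{j\ge0}\varrho_j(a_j-a_{j-1}).
\]
On the other hand, Lemma \ref{lm:close} gives
\[
\langle z,z'\rangle=a_0+\langle T(z),T(z')\rangle\le K\eps^{1/p}+\langle\hat T(z),\hat T(z')\rangle .
\]
Hence $\sum_j(1-\varrho_j)(a_j-a_{j-1})\le\kappa^2$ for a suitable $K_1$. The indices with $a_j>\langle z,z'\rangle-\kappa$ have increments $a_j-a_{j-1}$ adding up to at least $\kappa$. One of them must satisfy $1-\varrho_j\le\kappa$.
\end{proof}

\subsection{From the Hilbert--Schmidt norm to the trace}

Closeness in norm does not prevent $\rho_t$ from putting mass on many nearly orthogonal directions. The next lemma does, and it is here that we need the rate of relaxation.

\begin{lm}\label{lm:trace}
For large $t$, we have $\int C(t,u)^{k-2}\rho_t(\td u)\le K$. Moreover, uniformly over finite dimensional subspaces $V\subset\cH$,
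\[
\int C(t,u)^{k-2}\dist(x_u,V)^2\,\rho_t(\td u)\le\sum_{0\le j\le\infty}w_j\dist(y_j,V)^2+o(1).
\]
\end{lm}
\begin{proof}
Consider the nonnegative operators
\[
A=T[y]=\int C(t,u)^{k-2}x_u\otimes x_u\,\rho_t(\td u),\qquad \hat A=\hat T[y]=\sum_jw_jc_j^{k-2}\,y_j\otimes y_j .
\]
By \eqref{eq:close} and \eqref{eq:upper}, the Hilbert--Schmidt norm of $A-\hat A$ is at most $Kt^{-2/9}$.

Summing \eqref{eq:length} over dyadic intervals shows that, for $t\ge1$, the curve $(x_u)_{u\le t}$ has length at most $Kt^{1/6}$. For fixed $\eta\in(0,1/2]$, it therefore has an $\eta$-net with $n\le Kt^{1/6}/\eta$ points. Let $\Pi$ be the projection onto the orthogonal complement of $V$ in the span of $V$ and the net. Its rank is at most $n$, and
\[
\dist(x_u,V)^2\le|\Pi x_u|^2+\eta^2,\qquad |\Pi y_j|\le\dist(y_j,V).
\]
Furthermore,
\[
|\tr\Pi(A-\hat A)|\le K\sqrt n\,t^{-2/9}\le K\eta^{-1/2}t^{1/12-2/9}=o(1).
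\]
Combining these estimates gives
\[
\int C(t,u)^{k-2}\dist(x_u,V)^2\rho_t(\td u)\le\sum_jw_j\dist(y_j,V)^2+\eta^2\tr A+o(1).
\]
For $V=\{0\}$ the left side is $\tr A$, and $\sum_jw_j\le\sqrt k$ by \eqref{eq:That}. Taking $\eta=1/2$ gives $\tr A\le K$, which is the first claim. The second follows by letting $\eta\to0$ after $t\to\infty$.
\end{proof}

\subsection{The support of the response}

Define $\Delta_t(u)=\min_{0\le j\le\infty}|x_u-y_j|$.

\begin{lm}\label{lm:support}
For every $\delta>0$,
\[
\lim_{t\to\infty}\int_{\{u:\,C(t,u)\ge\delta\}}\Delta_t(u)^2\,\rho_t(\td u)=0 .
\]
\end{lm}
\begin{proof}
Fix an integer $D\ge2$. For $1\le a<D$, let $j_a$ be the first index with $c_j^2\ge a/D$. Let $j_0=-1$, $j_D=\infty$ and $P_\infty=I$. The vectors $d_a=(P_{j_a}-P_{j_{a-1}})y$, for $1\le a\le D$, are orthogonal, have nonnegative coordinates, and add up to $y$. By \eqref{eq:mesh}, $1/(2D)\le|d_a|^2\le2/D$ for large $t$.

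Let $V$ be their span. Then $y\in V$ and $\dist(y_j,V)^2\le\min\{1,2/(Dc_j^2)\}$. Lemmas \ref{lm:close} and \ref{lm:trace} give
\begin{equation}\label{eq:V}
\int_{\{C(t,u)\ge\delta\}}\dist(x_u,V)^2\rho_t(\td u)\le K\delta^{2-k}D^{-1/2}+o(1).
\end{equation}

By Theorem \ref{thm:main} (ii), the smallest $u$ with $C(t,u)\ge\delta$ tends to infinity with $t$. So Lemma \ref{lm:common} applies to $z=x_u$ and $z'=y$ for all such $u$, with a single $\kappa=o(1)$. Let $j$ be the level that it provides. The numbers $\langle z-P_jz,d_a\rangle$ are nonnegative, and their sum is at most $\kappa$. Therefore the projection of $z-P_jz$ on $V$ has norm at most $\sqrt{2D}\,\kappa$. It follows that the projection of $z$ on $V$ has norm at most $|P_jz|+\sqrt{2D}\,\kappa$, and so
\[
1-|P_jz|^2\le\dist(z,V)^2+2\sqrt{2D}\,\kappa .
\]
Now $|z-z_j|^2=2-2|P_jz|\le2(1-|P_jz|^2)$ and $|z_j-y_j|^2\le2\kappa$. Hence
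\[
\Delta_t(u)^2\le4\dist(x_u,V)^2+o(1),
\]
uniformly over the $u$ under consideration. This set of times has $\rho_t$-mass at most $K\delta^{2-k}$, by Lemma \ref{lm:trace}. We conclude from \eqref{eq:V} by letting $t\to\infty$ and then $D\to\infty$.
\end{proof}

\section{The Ornstein--Uhlenbeck representation of the spin distribution}

We keep the notation of the previous section. Let $\pi_t$ be the image of $\rho_t$ under the map $u\mapsto C(t,u)$. By \eqref{eq:nu}, part (iii) of Theorem \ref{thm:main} says that $\pi_t\to\nu$ weakly on $[0,1]$. We first prove this away from $0$.

\begin{lm}\label{lm:vague}
If $\varphi$ is continuous on $[0,1]$ and $\varphi(c)=O(c^{k-1})$, then $\int\varphi\,\td\pi_t\to\int\varphi\,\td\nu$.
\end{lm}
\begin{proof}
By Lemma \ref{lm:trace}, for large $t$,
\begin{equation}\label{eq:tight}
\int c^{k-2}\,\pi_t(\td c)\le K,\qquad\text{and so}\qquad\int_{[0,\delta)}c^{k-1}\,\pi_t(\td c)\le K\delta .
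\end{equation}
It therefore suffices to show that every vague limit point $\pi$ of $\pi_t$ on $(0,1]$ equals $\nu$.

For $a\in(0,1)$, let $g_a(c)=\min\{c,a^2/c\}$, which is $1$-Lipschitz. By \eqref{eq:mesh}, we can choose $j=j(t)$ with $c_j\to a$. By \eqref{eq:anc},
\[
\langle y_i,y\rangle=c_i,\qquad\langle y_i,P_jy\rangle=g_{c_j}(c_i)=g_a(c_i)+o(1),
\]
uniformly in $i$. It follows that, uniformly in $u$,
\[
|\langle x_u,P_jy\rangle-g_a(C(t,u))|\le2\Delta_t(u)+o(1).
\]
Both terms on the left lie in $[0,C(t,u)]$, because all coordinates are nonnegative. We now pair \eqref{eq:two} with $(P_jy)^{\otimes k}$. Using Lemma \ref{lm:support} where $C(t,u)\ge\delta$, and \eqref{eq:tight} elsewhere, we find
\[
\int g_a^k\,\td\pi_t=\langle T,(P_jy)^{\otimes k}\rangle+o(1)=\sum_iw_i\,g_a(c_i)^k+o(1)=\int g_a^k\,\td\nu+o(1).
\]
Thus $\int\min\{c^{2k},a^{2k}\}\,c^{-k}\,\pi(\td c)$ equals the same integral against $\nu$, for all $a\in(0,1)$. The right derivative of this integral with respect to $a^{2k}$ is $\int_{(a,1]}c^{-k}\pi(\td c)$. These numbers determine $\pi$, so $\pi=\nu$.
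\end{proof}

It remains to show that no response is lost at $c=0$.

\begin{lm}\label{lm:total}
The total response $\chi(t)=\int_0^tR(t,u)\,\td u$ converges to $\sqrt{k/p}$.
\end{lm}
\begin{proof}
Recall that $\Lambda=\sqrt{pk}$ and $\mu(t)\to2\Lambda$. By Lemma \ref{lm:vague},
\[
\int_0^t\Sigma(t,u)\,\td u=k\sqrt p\int c^{k-1}\,\pi_t(\td c)\to2\Lambda-\frac\Lambda k .
\]
Integrating \eqref{eq:R} over $s$ gives
\begin{equation}\label{eq:chi}
\chi'(t)=1-\mu(t)\chi(t)+\int_0^t\Sigma(t,u)\chi(u)\,\td u .
\end{equation}
If $t$ is large and $\chi(t)=\max_{u\le t}\chi(u)$, then $\chi'(t)\le1-\Lambda\chi(t)/(2k)$. So $\chi$ is bounded. For fixed $s$, Theorem \ref{thm:main} (ii) then gives $\int_0^s\Sigma(t,u)\,\td u\to0$.

Let $\chi^+$ and $\chi^-$ be the upper and lower limits of $\chi$. The last integral in \eqref{eq:chi} is asymptotically between $(2\Lambda-\Lambda/k)\chi^-$ and $(2\Lambda-\Lambda/k)\chi^+$. Hence
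\[
2\Lambda\chi^+\le1+(2\Lambda-\Lambda/k)\chi^+,\qquad 2\Lambda\chi^-\ge1+(2\Lambda-\Lambda/k)\chi^- ,
\]
and $\chi^+=\chi^-=k/\Lambda=\sqrt{k/p}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (iii) and (iv)]
By Lemma \ref{lm:total}, the total mass of $\pi_t$ converges to $\sqrt k=\nu((0,1])$. Together with Lemma \ref{lm:vague}, this shows that $\pi_t\to\nu$ weakly on $[0,1]$. Dividing by $\sqrt p$ gives (iii).

For (iv), take $s,s'$ with $C(t,s),C(t,s')\ge\delta$, and let $y_i,y_{i'}$ be the ancestors closest to $x_s,x_{s'}$. Then $C(t,s)$, $C(t,s')$ and $C(s,s')$ differ from $c_i$, $c_{i'}$ and $\langle y_i,y_{i'}\rangle$, respectively, by at most $\Delta_t(s)+\Delta_t(s')$. By \eqref{eq:anc}, the absolute value in (iv) is at most $K\delta^{-1}(\Delta_t(s)+\Delta_t(s'))$. By Lemma \ref{lm:support}, these pairs contribute $o(1)$. By (iii), the other pairs contribute at most $K\delta+o(1)$. Let $\delta\to0$.
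\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spin}]
Condition on the times $s_l$. The joint law of the vectors $\sigma(s_0),\ldots,\sigma(s_n)$ is invariant under rotations, and their overlaps converge by \eqref{eq:limit}. Any fixed number of entries of a Haar orthogonal matrix, multiplied by $\sqrt N$, converge to independent standard Gaussians. So as $N\to\infty$, the rows $(\sigma_i(s_l))_{0\le l\le n}$, for $i\le m$, converge to independent centered Gaussian vectors with covariance $(C(s_l,s_{l'}))_{l,l'}$.

By Theorem \ref{thm:main} (iii), as $t\to\infty$ the vector $(C(t,s_l))_l$ converges in distribution to $(e^{-\theta_l})_l$. By (iv), the covariance matrix then converges in distribution to $(e^{-|\theta_l-\theta_{l'}|})_{l,l'}$, and the theorem follows.
\end{proof}

\appendix
\section{Computations for the Response Function}\label{appendix}

We prove Lemma \ref{lm:flow}, together with the bound on $R$ used in Lemma \ref{lm:depth}.

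\subsection{Construction of the solution}

The vector field \eqref{eq:v} is a continuous polynomial on $\cH$, and $\langle v(y),y\rangle=pf(y)(1-|y|^2)$. So the flow exists for all time and stays on the unit sphere. \emph{Define}
\[
C(t,s)=\langle x_t,x_s\rangle,\qquad E(t)=\sqrt p\,f(x_t),\qquad \mu=pE .
\]
Then $E'=p|v(x_t)|^2=|\dot x_t|^2$. The vector $\hat x_t=e^{\int_0^t\mu}x_t$ has derivative $\sqrt p\,e^{-(k-1)\int_0^t\mu}\,\nabla f(\hat x_t)$. The map $\nabla f(y)=S_yy+kS_y^*y$ preserves nonnegativity of the coordinates. By Picard iteration, the coordinates of $\hat x_t$ are nonnegative and nondecreasing. Hence $x_t\in\cS$ and $0<C\le1$.

Next we \emph{define} $R$ by solving \eqref{eq:R} with this $C$ and $\mu$. The function $\hat R(t,s)=e^{\int_s^t\mu}R(t,s)$ must satisfy
\[
\partial_t\hat R(t,s)=\int_s^t\xi''(C(t,u))\hat R(t,u)\hat R(u,s)\,\td u,\qquad\hat R(s,s)=1 .
\]
Here $0\le\xi''(C)\le\Lambda^2=pk$. As in \cite{GM}, the Picard iterates increase, and their increments are dominated by those for the constant kernel $\Lambda^2$. The solution for the constant kernel is $G(t-s)$, where
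\[
G(\tau)=\sum_{n\ge0}\frac1{n+1}\binom{2n}{n}\frac{(\Lambda\tau)^{2n}}{(2n)!}.
\]
So $R$ exists for all times, and
\begin{equation}\label{eq:Rbound}
0\le R(t,s)\le e^{-\int_s^t\mu}\,G(t-s).
\end{equation}
The generating function of the Catalan numbers gives, for $\alpha\ge0$,
\begin{equation}\label{eq:laplace}
\Lambda\int_0^\infty e^{-2\Lambda\tau\cosh\alpha}\,G(\tau)\,\td\tau=e^{-\alpha}.
\end{equation}

\subsection{Verification of the equations}

Let $\tilde x_t$ be the right side of \eqref{eq:rep}. By \eqref{eq:R} and Fubini's theorem,
\begin{equation}\label{eq:tilde}
\dot{\tilde x}_t=-\mu(t)\tilde x_t+\int_0^t\Sigma(t,u)\tilde x_u\,\td u+\sqrt p\,\Gamma x_t^{\otimes k}.
\end{equation}
By \eqref{eq:S}, we have $k\sqrt p\,S_{x_t}^*\tilde x_t=\int_0^t\Sigma(t,u)x_u\,\td u$. Subtracting the equation for $x_t$, we see that $z_t=\tilde x_t-x_t$ solves
\[
\dot z_t=-\mu(t)z_t+\int_0^t\Sigma(t,u)z_u\,\td u+k\sqrt p\,S_{x_t}^*z_t,\qquad z_0=0 .
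\]
By Gronwall's inequality $z_t=0$, which proves \eqref{eq:rep}. It follows that
\[
\sqrt p\,\langle\Gamma x_t^{\otimes k},x_s\rangle=\int_0^s\xi'(C(t,u))R(s,u)\,\td u .
\]
For $s=t$ this is \eqref{eq:E}, and the inner product of \eqref{eq:tilde} with $x_s$ is \eqref{eq:C}.

Finally, in integrated form \eqref{eq:R}--\eqref{eq:E} is a Volterra system with polynomial nonlinearities. Gronwall's inequality, applied to the supremum over $0\le s\le t'\le t$ of the difference of two continuous solutions, gives uniqueness. This completes the proof of Lemma \ref{lm:flow}.

\end{document}
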